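\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\var}{\mathrm{var}}

\begin{document}
\title{On the limits of conditional inference in high-dimensional regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines how accurately one coefficient of a linear regression can be estimated, conditionally on the covariates, when there are $n$ observations, $p>n$ covariates and at most $s$ non-zero nuisance coefficients. The design is a typical realization of a Gaussian one, and no sparsity is required of the inverse Fisher information matrix. The optimal error is of order $n^{-1/2}+s\psi/n$, where $\psi=\log(ep/s^2)$ if $s^2\le p$ and $\psi=\{\log(ep/n)/\log(es^2/n)\}^{1/2}$ otherwise. It is attained by approximate orthogonalization followed by a non-linear correction, and improves the order $s\log p/n$ associated with the debiased lasso by a factor of up to $(\log n)^{3/2}$. Inference at the parametric rate is possible if and only if $s\log(ep/n)=O(n^{1/2})$. The formula is proved for a range that includes $s\le n^{1-\eta}$ for every $\eta>0$. It is also shown not to extend to all $s$: when $p=s^2$ it fails whenever $s=n^{1-o(1)}$.
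\end{abstract}

\noindent{\bf Some key words:} conditionality; debiased lasso; fixed design; minimax rate; moment matching; nuisance parameters; parameter orthogonalization.

\section{Introduction}\label{secIntro}

We study a single coefficient $\beta_v$ in a sparse linear regression with more covariates than observations. Battey and Reid (2021) argued that inference should be conditional on the covariate matrix $X$, and should not rest on sparsity of the inverse Fisher information matrix. They proposed a linear estimator based on approximate orthogonalization. Their Proposition 3 states that its bias is $O(s/n)$, which would justify normal-theory intervals when $s=o(n^{1/2})$. We show that no linear estimator has this property uniformly, and then find what can be achieved by arbitrary estimators.

The benchmark is the debiased lasso (Zhang and Zhang, 2014; van de Geer et al., 2014). The version of Javanmard and Montanari (2014) needs no sparsity of the inverse information. It has a remainder of order $s\log p/n$, and is asymptotically normal when $s=o(n^{1/2}/\log p)$. Cai and Guo (2017) proved that this order is optimal, on average over $X$, provided that $s\le p^{\zeta}$ with $\zeta<1/2$. The same restriction appears in the recent work of Xie and Huang (2026). It excludes all $s\ge p^{1/2}$, and it excludes the threshold for parametric inference when $p=n^{1+o(1)}$.

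In these regions the benchmark can be beaten. Section \ref{secOrth} constructs an estimator with a smaller remainder, and \S\ref{secTheory} gives a matching conditional lower bound. One consequence is that $\log p$ can be replaced by $\log(ep/n)$ in the condition for asymptotic normality, and by nothing of smaller order. Thus the condition $s=o(n^{1/2})$ sought by Battey and Reid suffices exactly when $p=O(n)$. The lower bound holds for every well-conditioned covariance matrix, including the identity. For conditional inference, therefore, sparsity of the inverse information is neither needed nor helpful.

The upper bound leaves out some values $s=n^{1-o(1)}$. Proposition \ref{propRange} shows that an exclusion of this kind is unavoidable, but we do not find the exact rate on the excluded set. Section \ref{secLit} discusses earlier work and the sources of the techniques used.

\section{Approximate orthogonalization and its correction}\label{secOrth}

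Write $x_w$ for the $w$th column of $X$. The model is
\[
Y=x_v\beta_v+X_{-v}\beta_{-v}+\varepsilon,\qquad \varepsilon\sim N(0,\tau I_n),\qquad \beta\in\mathcal B_s=\{\beta:\|\beta_{-v}\|_0\le s\},
\]
where $s\ge1$ is a known bound. To give meaning to a typical design, the rows of $X$ are drawn independently from $N(0,\Sigma)$, the eigenvalues of $\Sigma$ lying in $[\kappa^{-1},\kappa]$. The matrix $X$ is then held fixed. Limits are as $n\to\infty$, with $\kappa\ge1$ and $\gamma\in(0,1/2]$ constant. Throughout,
\begin{equation}\label{eqStand}
p\ge(1+\gamma)n,\qquad s\log(ep/s)\le c_0n,
\end{equation}
where $c_0>0$ is small and depends only on $\kappa$. Put $L=\log(ep/n)$, $B=\log(es^2/n)$ and
\begin{equation}\label{eqRate}
r_n=\frac1{n^{1/2}}+\frac{s\psi}{n},\qquad
\psi=\begin{cases}\log(ep/s^2),&s^2\le p,\\ (L/B)^{1/2},&s^2>p.\end{cases}
\end{equation}

For a vector $q=q(X)$ with $q^Tx_v=1$, let $\vartheta_w=q^Tx_w$. Then
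\[
q^TY=\beta_v+b_v+q^T\varepsilon,\qquad b_v=\sum_{w\ne v}\vartheta_w\beta_w .
\]
Battey and Reid minimize a combination of $\|q\|^2$ and $\sum\vartheta_w^2$, and neglect $b_v$. We control the $\vartheta_w$ differently and estimate $b_v$. There are three regimes:
\[
\text{(I) } p\ge s^{2+\gamma};\qquad \text{(II) } p<s^{2+\gamma},\ L>B/2;\qquad \text{(III) } L\le B/2 .
\]
In regime (III), $s^2>p$. Below, $C_1$ is a large constant depending only on $\kappa$.

First, let $q$ minimize $\|q\|$ subject to $q^Tx_v=1$ and
\begin{equation}\label{eqq}
\sum_{w\ne v}\exp(n\vartheta_w^2/C_1)\le2p\quad\text{in (I) and (II)},\qquad
\max_{w\ne v}n\vartheta_w^2\le C_1L\quad\text{in (III)}.
\end{equation}

Second, split the rows into parts $(X^{(1)},Y^{(1)})$ and $(X^{(2)},Y^{(2)})$ of sizes $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. Let $\beta^0$ minimize $\|Y^{(1)}-X^{(1)}\beta\|$ over $\mathcal B_s$, and estimate $\tau$ by
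\[
V_n=\|Y^{(1)}-X^{(1)}\beta^0\|^2/(n_1+n^{2/3}).
\]
In regime (I) the estimator is $\widehat\beta_v=q^TY-\sum_{w\ne v}\vartheta_w\beta^0_w$.

Third, in regimes (II) and (III), we estimate the bias that remains. Choose a $p\times n_2$ matrix $M$, depending only on $X$, with rows $M_w$ of length $d_w$. Let $R_{wu}=M_wM_u^T/(d_wd_u)$. We require that, for all $w$ and all index sets $S,T$ of size at most $4s$,
\begin{equation}\label{eqM}
\begin{gathered}
\|(MX^{(2)}-I)_{TS}\|\le C_1(s\log p/n)^{1/2},\\
C_1^{-1}\le nd_w^2\le C_1,\qquad \|R_{TT}\|\le C_1,\qquad \textstyle\sum_uR_{wu}^8\le C_1 .
\end{gathered}
\end{equation}
Define
\[
y_w=\frac{M_w(Y^{(2)}-X^{(2)}\beta^0)}{V_n^{1/2}d_w},\qquad a_w=n\vartheta_wd_w,\qquad \Lambda=3C_1\psi,\qquad \lambda_w=\Lambda/|a_w| .
\]
Omitting terms with $a_w=0$, the estimator is
\begin{equation}\label{eqEst}
\widehat\beta_v=q^TY-\sum_{w\ne v}\vartheta_w\beta_w^0-\frac{V_n^{1/2}}{n}\sum_{w\ne v}a_wf_{\lambda_w}(y_w).
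\end{equation}

The functions $f_\lambda$ are built so that, for a standard normal variable $\xi$, the mean $\mathcal Hf_\lambda(x)=\E f_\lambda(x+\xi)$ is within $O(\lambda)$ of $x$ everywhere and is very flat at zero. Fix an integer $J$ with $2J\ge13+8/\gamma$. For a smooth odd function $g$, let $\Pi g$ be the linear combination of $\sin(jx/J)$, $j=1,\dots,J$, whose derivatives at zero agree with those of $g$ up to order $2J$. It exists and is unique, as the equations form a Vandermonde system. The operator $\mathcal H$ multiplies $\sin(\omega x)$ by $e^{-\omega^2/2}$, so it is invertible on trigonometric sums. Let $P$ be $\Pi$ applied to the identity function, let $t_\lambda(y)=y\,1\{|y|>\lambda\}$, and set
\[
f_\lambda(y)=y-\mathcal H^{-1}\{\lambda P(\cdot/\lambda)\}(y)\quad(\lambda<1),\qquad
f_\lambda=t_\lambda-\mathcal H^{-1}\Pi\mathcal Ht_\lambda\quad(\lambda\ge1).
\]

\begin{remark}
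Each non-zero nuisance coefficient contributes $O(|a_w|\lambda_w)=O(\psi)$ to the bias of the last sum in \eqref{eqEst}. Flatness is needed because the means of the other $y_w$ are small but not zero, and there are nearly $p$ of them. The leading term $q^TY$ uses the whole sample, so splitting costs no first-order efficiency.
\end{remark}

\section{Inferential properties}\label{secTheory}

Constants $c,C>0$ may change between occurrences. They depend on $\kappa$ and $\gamma$ and, in the lower bounds, on the stated probability levels. All proofs are in Appendix \ref{secProofs}. We first explain why a correction is needed.

\begin{prop}\label{propLinear}
With probability tending to one, every $q$ with $q^Tx_v=1$ satisfies
\[
(p-1)^{-1}\sum_{w\ne v}\vartheta_w^2\ge c\|q\|^2,\qquad \|q\|^2\ge c/n .
\]
\end{prop}

A single nuisance coefficient equal to one, suitably placed, therefore gives a bias of order at least $n^{-1/2}$. So Proposition 3 of Battey and Reid (2021) cannot hold uniformly over bounded sparse vectors, for any choice of $q$. Their simulations agree with this: the median of $\vartheta_w^2$ is about $0.013$ at $n=35$ and $0.0065$ at $n=70$, which is proportional to $n^{-1}$ rather than $n^{-2}$.

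For the upper bound we assume that
\begin{equation}\label{eqRange}
p\ge s^{2+\gamma}\qquad\text{or}\qquad n/s\ge\max\{(p/s)^\gamma,(\log n)^4\}.
\end{equation}
For large $n$ this holds for every $p$ if $s\le n^{1-2\gamma}$. If $p=O(n)$, it holds for all $s\le n/(\log n)^4$.

\begin{prop}\label{propUpper}
Assume \eqref{eqStand} and \eqref{eqRange}. There is a set of designs, of probability tending to one, on which $q$ exists, $\|q\|^2\le C/n$, and $M$ exists in regimes (II) and (III). On this set $\widehat\beta_v-\beta_v=q^T\varepsilon+\Delta$, where for $t\ge1$
\[
\pr\bigl(|\Delta|>Ct\,\tau^{1/2}s\psi/n\mid X\bigr)\le t^{-2}+o(1),
\]
and, with conditional probability $1-o(1)$,
\begin{equation}\label{eqV}
1\le\tau/V_n\le1+C\{n^{-1/3}+s\log(ep/s)/n\}.
\end{equation}
The $o(1)$ terms are uniform over these designs, $\beta\in\mathcal B_s$ and $\tau>0$.
\end{prop}

Hence $\widehat\beta_v\pm C_\alpha V_n^{1/2}r_n$ has conditional coverage at least $1-\alpha$ for large $n$ and a suitable constant $C_\alpha$. Neither $\Sigma$ nor $\tau$ is used in its construction.

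To assess optimality, fix $\alpha\in(0,1/2)$. Let $\ell_n(X)$ be the infimum of those $\ell$ for which some estimator $T$, allowed to depend on $\Sigma$ and $\tau$, satisfies
\[
\sup_{\beta\in\mathcal B_s}\pr(|T-\beta_v|>\tau^{1/2}\ell\mid X)\le\alpha .
\]

\begin{prop}\label{propLower}
Assume \eqref{eqStand}. For each $\delta>0$ there is a $c>0$ such that $\pr\{\ell_n(X)\ge cr_n\}\ge1-\delta$ for all large $n$.
\end{prop}

Propositions \ref{propUpper} and \ref{propLower} give the main result: under \eqref{eqStand} and \eqref{eqRange}, $\ell_n(X)$ is of exact order $r_n$ in probability. Three special cases, with $\eta>0$ fixed, are as follows.
\[
\begin{array}{lll}
\text{range}&\text{optimal order}&\text{gain over }s\log p/n\\ \hline
s\le p^{1/2-\eta}&n^{-1/2}+s\log p/n&\text{none}\\
p\ge n^{1+\eta},\ p^{1/2}\le s\le n^{1-\eta}&s/n&\log n\\
p=O(n),\ n^{1/2+\eta}\le s\le n/(\log n)^4&s/\{n(\log n)^{1/2}\}&(\log n)^{3/2}
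\end{array}
\]
The threshold for parametric inference can be stated without \eqref{eqRange}.

\begin{prop}\label{propRootn}
Assume \eqref{eqStand}. Then $\ell_n(X)=O_p(n^{-1/2})$ if and only if $s\log(ep/n)=O(n^{1/2})$. If $s\log(ep/n)=o(n^{1/2})$, then
\[
\sup_{\beta\in\mathcal B_s,\,\tau>0}\ \sup_{z\in\mathbb R}\Bigl|\pr\Bigl(\frac{\widehat\beta_v-\beta_v}{V_n^{1/2}\|q\|}\le z\Bigm|X\Bigr)-\Phi(z)\Bigr|\to0
\]
in probability, and $n\|q\|^2\le\{1+o_p(1)\}(\Sigma^{-1})_{vv}$.
\end{prop}

The asymptotic variance is thus no larger than that given by the inverse Fisher information. It is natural to conjecture that $r_n$ is the correct order throughout \eqref{eqStand}. This is false.

\begin{prop}\label{propRange}
Assume \eqref{eqStand}, with $\Sigma=I$ and $p=s^2$. If $\log s/\log n\to1$, then $\ell_n(X)/r_n\to\infty$ in probability.
\end{prop}

For $\Sigma=I$ and $p=s^2$, therefore, $\ell_n(X)$ is of order $r_n$ if and only if $\limsup\log s/\log n<1$. This is exactly the condition that \eqref{eqRange} holds for some $\gamma$. The reason for the failure is that, when $s$ is nearly as large as $n$, there are enough sparse vectors for a suitable mixture of them to imitate any fixed number of moments of a competing signal.

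\section{The debiased lasso and related work}\label{secLit}

In regime (I) our estimator is a variant of those of Zhang and Zhang (2014) and Javanmard and Montanari (2014), and the order of the upper bound is not new. The improvement in the other regimes comes from the constraints \eqref{eqq} and from the last term of \eqref{eqEst}.

If coverage is averaged over $X$ and $\Sigma$ is known, the parametric rate extends to much larger $s$ (Cai and Guo, 2017; Javanmard and Montanari, 2018; Bellec and Zhang, 2022). This is consistent with Proposition \ref{propLower}, whose least favourable coefficients depend on the realized design. Armstrong, Koles\'ar and Kwon (2020) do condition on $X$, but bound the magnitude of $\beta_{-v}$. Their parameter space is convex and linear estimators are nearly optimal.

\begin{remark}
Proposition \ref{propUpper} also improves the upper bound of Cai and Guo (2017) for their unconditional problem, in which $\Sigma$ and $\tau\le1$ are unknown and $\kappa>1$. For all $s^2\le p$ the improved order is optimal there too, by a refinement of their argument. The term $n^{-1/2}$ comes from two-point testing. For the other term, let $u$ be the indicator of one uniformly chosen nuisance index from each of $s$ disjoint groups of size $\lfloor(p-1)/s\rfloor$, and let $b=(c\psi/n)^{1/2}u$ with $c$ small. Give $(Y_i,x_{iv},x_{i,-v})$ the identity covariance matrix, except that $x_{i,-v}$ has covariance $b$ with both $Y_i$ and $x_{iv}$. Then $\beta_{-v}=b/(1-\|b\|^2)$ and $\beta_v=-\|b\|^2/(1-\|b\|^2)$, so $|\beta_v|\ge cs\psi/n$. By Mehler's formula, the likelihood ratio of this mixture against $b=0$ has second moment
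\[
\E(1-2b^Tb')^{-n}\le\exp\{3(s^2/p)(e^{4c\psi}-1)\}\le e^{12ec},
\]
where $b'$ is an independent copy of $b$. This is arbitrarily close to one.
\end{remark}

Several ingredients come from the theory of the Gaussian sequence model. The factor $\log(ep/s^2)$ and the associated thresholding appear in Collier, Comminges and Tsybakov (2017). Trigonometric estimators, and the gain of the square root of a logarithm, occur in estimating the null distribution in multiple testing (Jin and Cai, 2007; Carpentier et al., 2021; Kotekal and Gao, 2024). Lemma \ref{lemMoment} is a polynomial counterpart of the lower-bound constructions for that problem, using moment matching as in Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). Second-moment calculations for random designs follow Ingster, Tsybakov and Verzelen (2010). The replacement of $\log p$ by $\log(ep/n)$ in \eqref{eqq} is analogous to the discrepancy bound of Spencer (1985). The last step in the proof of Proposition \ref{propRange} is a soft-covering argument in the spirit of Han and Verd\'u (1993).

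\section{Concluding remarks and some open problems}\label{secDiscuss}

The exact conditional rate remains open when \eqref{eqRange} fails. The estimator for regime (I) needs only \eqref{eqStand}, so the rate there lies between $r_n$ and $n^{-1/2}+s\log p/n$. Proposition \ref{propRange} shows that the lower of these is not always attained.

The unconditional rate with unknown $\Sigma$ is also open for $s^2>p$, and need not equal $r_n$. When $p$ is proportional to $n$, Lu (2026) obtains a polynomial unconditional rate over coefficient vectors of bounded norm, with no sparsity at all.

The estimator uses a best-subset fit and the constraints \eqref{eqM}, and we make no claim that it can be computed in polynomial time. It also uses normality of the errors, whereas the central limit theorem of Battey and Reid needs only moment conditions. It would be useful to know whether the threshold in Proposition \ref{propRootn} can be reached without either limitation.

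\appendix
\section{Proofs for Section \ref{secTheory}}\label{secProofs}

\subsection{Preliminaries}

We write $\varphi_t$ for the density of $N(0,tI)$ and $H_k$ for the Hermite polynomials, with $\E H_k(\xi)^2=k!$. Auxiliary notation is local to each proof.

The singular values of an $N\times m$ standard Gaussian matrix, $N\ge m$, lie within $m^{1/2}+t$ of $N^{1/2}$, except with probability $2e^{-t^2/2}$ (Davidson and Szarek, 2001). Apply this on subspaces of dimension at most $2k$ and take a union bound. If $\widehat\Sigma$ is the second-moment matrix of $N$ rows of $X$, $k\log(ep/k)\le N$ and $U,U'\in\{I,\Sigma^{-1}\}$, then with probability tending to one
\begin{equation}\label{eqRIP}
\max_{|S|,|T|\le k}\|\{U(\widehat\Sigma-\Sigma)U'\}_{TS}\|\le C\{k\log(ep/k)/N\}^{1/2}.
\end{equation}

Mehler's formula has two standard consequences. First, let the $\xi_w$ be jointly normal and standardized, with correlation matrix $R$, and let $F_w=\sum_kc_{kw}H_k/(k!)^{1/2}$. Then
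\begin{equation}\label{eqHermite}
\var\sum_wF_w(\xi_w)=\sum_{k\ge1}c_k^TR^{\circ k}c_k ,
\end{equation}
where the entrywise powers satisfy $\|R^{\circ k}\|\le\|R\|$ by Schur's product theorem. Second, let $Z$ have $N$ independent $N(0,\Psi)$ rows, let $b^T\Psi b=b'^T\Psi b'=\sigma^2$, and put $Q=\varphi_{1+\sigma^2}$. Then
\begin{equation}\label{eqMehler}
\E\int\frac{\varphi_1(y-Zb)\varphi_1(y-Zb')}{Q(y)}\,dy=\Bigl(1-\frac{b^T\Psi b'}{1+\sigma^2}\Bigr)^{-N}.
\end{equation}

Given $k$ disjoint groups of $d$ indices, a \emph{selection vector} $u$ is the indicator of one index chosen uniformly and independently from each group. For independent copies, $u^Tu'$ is binomial with index $k$ and parameter $1/d$, so
\begin{equation}\label{eqBin}
\E e^{tu^Tu'}\le\exp\{(k/d)(e^t-1)\}.
\end{equation}

\subsection{Proof of Proposition \ref{propLinear}}

We have $\sum_{w\ne v}\vartheta_w^2=\|X_{-v}^Tq\|^2$. By the singular value bound, with probability tending to one this is at least $(4\kappa)^{-1}\{(p-1)^{1/2}-n^{1/2}\}^2\|q\|^2\ge cp\|q\|^2$ for all $q$. Also $\|q\|\ge1/\|x_v\|$ and $\|x_v\|^2\le2\kappa n$. \qed

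\subsection{Proof of Proposition \ref{propUpper}}

Let $K=2J-6\ge7+8/\gamma$ and $g_\lambda=\mathcal Hf_\lambda$.

\begin{lemma}\label{lemf}
Put $\bar\lambda=\min(\lambda,1)$. With $C$ depending only on $J$:
\begin{itemize}
\item[(a)] $|g_\lambda(x)-x|\le C\lambda$ for all $x$.
\item[(b)] $|g_\lambda^{(k)}(x)|\le C\bar\lambda^{-6}|x/\bar\lambda|^K$ for $|x|\le\bar\lambda$ and $0\le k\le7$.
\item[(c)] $\var f_\lambda(x+\xi)$ is at most $Ce^{1/\lambda^2}$ if $\lambda<1$, and at most $C\lambda^2$ if $\lambda\ge1$. It is at most $Ce^{-\lambda^2/4}$ if $\lambda\ge1$ and $|x|\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\lambda<1$ we have $g_\lambda(x)=x-\lambda P(x/\lambda)$. The function $P$ is bounded, and $x-P(x)$ vanishes to order $2J+1$ at zero. This gives (a) and (b). The frequencies of $P(\cdot/\lambda)$ are at most $1/\lambda$, so $|f_\lambda(y)-y|\le C\lambda e^{1/(2\lambda^2)}$, which gives (c).

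For $\lambda\ge1$ and $|x|\le1$,
\[
\E t_\lambda(x+\xi)^2\le e^{-\lambda^2/4}\,\E\{(x+\xi)^2e^{(x+\xi)^2/4}\}\le Ce^{-\lambda^2/4}.
\]
Since $(\mathcal Ht_\lambda)^{(k)}(x)=\E\{t_\lambda(x+\xi)H_k(\xi)\}$, these derivatives are at most $Ce^{-\lambda^2/8}$ in modulus for $|x|\le1$ and $k\le2J+1$. So are the coefficients of $\Pi\mathcal Ht_\lambda$. Therefore $|f_\lambda-t_\lambda|\le Ce^{-\lambda^2/8}$ and $|f_\lambda(y)-y|\le C\lambda$, which give (a) and (c). Finally, $g_\lambda=\mathcal Ht_\lambda-\Pi\mathcal Ht_\lambda$ vanishes to order $2J+1$ at zero, and Taylor's theorem gives (b).
\end{proof}

\noindent\emph{Existence of $q$ and $M$.} The statements in this step hold with probability tending to one.

In regimes (I) and (II), take $z=X\Sigma^{-1}e_v$, where $e_v$ is the $v$th unit vector, and consider $q=z/z^Tx_v$. The law of large numbers gives
\begin{equation}\label{eqEff}
n\|q\|^2=\{1+o_p(1)\}(\Sigma^{-1})_{vv}.
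\end{equation}
As $z$ is independent of $X_{-v}$, the vector $X_{-v}^Tz/\|z\|$ is centred normal with covariance the corresponding block of $\Sigma$. Hence $n\vartheta_w^2\le2\kappa^2\xi_w^2$, for standard normal variables $\xi_w$ whose correlation matrix has norm at most $\kappa^2$. The sum $\sum_we^{\xi_w^2/8}$ has mean below $1.2p$ and, by \eqref{eqHermite}, variance $O(p)$. So this $q$ satisfies \eqref{eqq} when $C_1\ge16\kappa^2$.

In regime (III), let $k=\lceil c_1n/L\rceil$. If $c_1$ is small, \eqref{eqRIP} shows that $\|Xb\|^2/(n\|b\|^2)\in[(2\kappa)^{-1},2\kappa]$ for all $(k+1)$-sparse $b$. Split any $b\in\mathbb R^{p-1}$ into blocks of size $k$, in decreasing order of magnitude. The Euclidean norms of the blocks after the first sum to at most $\|b\|_1/k^{1/2}$, so
\[
\|x_v-X_{-v}b\|\ge(n/2\kappa)^{1/2}-(2\kappa n/k)^{1/2}\|b\|_1 .
\]
Thus the norm $\|x\|_*=\inf_b\{(2\kappa/n)^{1/2}\|x-X_{-v}b\|+2\kappa k^{-1/2}\|b\|_1\}$ has $\|x_v\|_*\ge1$. By the Hahn--Banach theorem there is a $q$ with $q^Tx_v=1$ and $|q^Tx|\le\|x\|_*$ for all $x$. It satisfies $\|q\|^2\le2\kappa/n$ and $n\vartheta_w^2\le4\kappa^2L/c_1$, as required.

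In regimes (II) and (III) we have $p<n^{5/2}$ and $s>n^{2/5}$. Take $M=n_2^{-1}\Sigma^{-1}X^{(2)T}$. Then $MX^{(2)}-I=\Sigma^{-1}(\widehat\Sigma-\Sigma)$ and $n_2MM^T=\Sigma^{-1}\widehat\Sigma\Sigma^{-1}$, so the first three conditions in \eqref{eqM} follow from \eqref{eqRIP}. With $k=1$, the same bound gives $|R_{wu}|\le C|(\Sigma^{-1})_{wu}|+C(\log p/n)^{1/2}$. The last condition follows, because the rows of $\Sigma^{-1}$ have bounded length and $p(\log p/n)^4\to0$.

From now on $X$ is fixed. We assume that $q$ and $M$ exist as above, and that $\|X^{(1)}b\|^2\ge cn\|b\|^2$ for $3s$-sparse $b$, as is permitted by \eqref{eqRIP}.

\medskip\noindent\emph{The pilot estimator.} Let $h=\beta-\beta^0$, with support $S$, so that $|S|\le3s$. Let $P_S$ be the projection onto the corresponding columns of $X^{(1)}$. The definition of $\beta^0$ gives
\[
\|X^{(1)}h\|\le2\|P_S\varepsilon^{(1)}\|,\qquad
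0\le\|\varepsilon^{(1)}\|^2-\|Y^{(1)}-X^{(1)}\beta^0\|^2\le\|P_S\varepsilon^{(1)}\|^2 .
\]
Chi-squared tail bounds, with a union bound over $S$, show that with probability $1-o(1)$ both $\|P_S\varepsilon^{(1)}\|^2\le C\tau s\log(ep/s)$ and $|\|\varepsilon^{(1)}\|^2/\tau-n_1|\le n^{2/3}$. On this event \eqref{eqV} holds and $\|h\|^2\le C\tau s\log p/n$.

In regime (I), $\Delta=\sum_{w\ne v}\vartheta_wh_w$. Therefore $|\Delta|\le\max|\vartheta_w|\,\|h\|_1\le C\tau^{1/2}s\log p/n$. Here $\log p\le C\psi$, which completes that case.

\medskip\noindent\emph{Reduction to a sequence model.} In the other regimes, condition on $Y^{(1)}$ in the event just described. Since $V_n\le\tau$, we may represent $\varepsilon^{(2)}$ as $V_n^{1/2}\varepsilon'+(\tau-V_n)^{1/2}\varepsilon''$, with $\varepsilon'$ and $\varepsilon''$ independent and standard normal. Then $y_w=\theta_w+\rho_w+\xi_w$, where
\[
\theta_w=\frac{h_w}{V_n^{1/2}d_w},\qquad
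\rho_w=\frac{\{(MX^{(2)}-I)h\}_w}{V_n^{1/2}d_w}+\Bigl(\frac\tau{V_n}-1\Bigr)^{1/2}\frac{M_w\varepsilon''}{d_w},\qquad
\xi_w=\frac{M_w\varepsilon'}{d_w}.
\]
Moreover $\Delta=V_n^{1/2}W/n$, with $W=\sum_{w\ne v}a_w\{\theta_w-f_{\lambda_w}(y_w)\}$.

Condition also on $\varepsilon''$, in the event $\max_w|M_w\varepsilon''/d_w|\le2(\log p)^{1/2}$, which has probability $1-o(1)$. Now $\theta$ and $\rho$ are fixed, and the $\xi_w$ are standard normal with correlation matrix $R$. It suffices to prove that $\E W^2\le Cs^2\Lambda^2$.

By \eqref{eqM}, \eqref{eqV} and the Cauchy--Schwarz inequality, whenever $|U|\le4s$,
\[
\sum_{w\in U}|\rho_w|\le s\bar\rho,\qquad \bar\rho=C\{(s/n)^{1/2}+n^{-1/6}\}\log n .
\]
Let $T$ consist of $S$ and the indices of the $s$ largest $|\rho_w|$. Outside $T$, $\theta_w=0$ and $|\rho_w|\le\bar\rho$.

Let $\lambda_*=\min(1,\min_w\lambda_w)$ and $\eta=(s/n)^{1/8}$. In regime (II), $\psi\ge2^{-1/2}$ and $\sum\exp(a_w^2/C_1^2)\le2p$. In regime (III), $a_w^2\le C_1^2L$ and $B\le\log(en)$. In either case $\lambda_*\ge c(\log n)^{-1/2}$. Together with \eqref{eqRange} and $s>n^{2/5}$, this gives
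\[
\lambda_*\ge c\eta,\qquad \bar\rho/\lambda_*\le C\eta\to0,\qquad \eta^{K-7}\le s/p .
\]
Since $|a_w|\le\Lambda/\lambda_*$, Lemma \ref{lemf}(b) now shows that
\begin{equation}\label{eqFlat}
\sum_{w\notin T}|a_wg_{\lambda_w}^{(k)}(\rho_w)|\le Cp\Lambda\eta^{K-7}\le Cs\Lambda\qquad(0\le k\le7).
\end{equation}

\noindent\emph{Bias.} By Lemma \ref{lemf}(a), the indices in $T$ contribute at most $Cs\Lambda+s\bar\rho\Lambda/\lambda_*$ to $|\E W|$. The others are covered by \eqref{eqFlat} with $k=0$. So $|\E W|\le Cs\Lambda$.

\medskip\noindent\emph{Variance.} Apply \eqref{eqHermite}, with $c_{kw}=a_wg_{\lambda_w}^{(k)}(\theta_w+\rho_w)/(k!)^{1/2}$. For $k\ge8$, the last condition in \eqref{eqM} gives $\|R^{\circ k}\|\le C_1$. For $k\le7$, separating the indices in $T$ from the rest gives
\[
c_k^TR^{\circ k}c_k\le2\|R_{TT}\|\,\|c_k\|^2+2\Bigl(\sum_{w\notin T}|c_{kw}|\Bigr)^2 .
\]
By \eqref{eqFlat} and then Lemma \ref{lemf}(c),
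\[
\var W\le Cs^2\Lambda^2+C\sum_wa_w^2\var f_{\lambda_w}(y_w)\le C\Lambda^2\Bigl(s^2+\sum_wE_w\Bigr).
\]
Here $E_w=\exp(2a_w^2/\Lambda^2)$ if $|a_w|>\Lambda$, and $E_w=\exp\{-\Lambda^2/(4a_w^2)\}$ otherwise. The indices in $T$ with $|a_w|\le\Lambda$ contribute $O(s\Lambda^2)$ and have been absorbed in the first term.

In regime (II), $\Lambda\ge2C_1$, and both forms of $E_w$ are at most $\exp(a_w^2/C_1^2-\Lambda/C_1)$. For the first, use $2a_w^2/\Lambda^2\le a_w^2/(2C_1^2)$ and $a_w^2\ge2C_1\Lambda$. For the second, use the inequality between arithmetic and geometric means. Thus $\sum E_w\le2pe^{-3\psi}\le2s^2$. In regime (III), $E_w\le e^{B/2}$, so $\sum E_w\le pe^{B/2}=s^2e^{L-B/2}\le s^2$. Markov's inequality completes the proof. \qed

\subsection{Proof of Proposition \ref{propLower}}\label{secLowerProof}

Take $\tau=1$, put $N=n-1$, and decrease $\delta$ so that $3\delta<1-2\alpha$. Two-point testing with $\beta_{-v}=0$ gives $\ell_n\ge c/\|x_v\|$. With probability tending to one, $\|x_v\|\le Cn^{1/2}$, so $\ell_n\ge cn^{-1/2}$.

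\medskip\noindent\emph{Reduction.} Rotate the sample space so that $x_v$ lies along the first axis, and write $b=\beta_{-v}$. The model becomes
\[
Y_1=\|x_v\|\beta_v+a^Tb+\varepsilon_1,\qquad Y'=Zb+\varepsilon' .
\]
Let $\Psi$ be the conditional covariance matrix of the other covariates given the $v$th; its eigenvalues lie in $[\kappa^{-1},\kappa]$. Given $x_v$, the vector $a$ is normal with covariance $\Psi$. Independently, $Z$ has $N$ independent $N(0,\Psi)$ rows.

Setting $\beta_v=-a^Tb/\|x_v\|$ makes $Y_1$ uninformative. Suppose that two priors $\pi_0,\pi_1$ for $b$, which may depend on $X$, have the following properties:
\begin{itemize}
\item each gives probability at least $1-\delta$ to $s$-sparse vectors, these having $a^Tb\le t_0$ under $\pi_0$ and $a^Tb\ge t_0+t$ under $\pi_1$;
\item the two marginal laws of $Y'$ are within $\delta$ in total variation.
\end{itemize}
Then
\begin{equation}\label{eqTest}
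\ell_n(X)\ge t/(2\|x_v\|).
\end{equation}
Otherwise an estimator would yield a test whose error probabilities sum to at most $2\alpha+2\delta<1-\delta$.

If $m\to\infty$ and $m\le p/4$, then with probability tending to one
\begin{equation}\label{eqOrder}
\text{at least $m$ of the $|a_w|$ exceed }c\{\log(p/m)\}^{1/2}.
\end{equation}
To see this, write $a=a'+\kappa^{-1/2}\xi$, with $\xi$ a standard normal vector independent of $a'$. Choose $z$ with $\pr(|\xi_1|>z)=2m/(p-1)$, so that $z\ge c\{\log(p/m)\}^{1/2}$. Given $a'$, the events $|a_w|>\kappa^{-1/2}z$ are independent, each with probability at least $2m/(p-1)$. Chebyshev's inequality gives \eqref{eqOrder}.

We now condition on $(x_v,a)$. By changing the signs of columns, which preserves the eigenvalues of $\Psi$, we may assume $a\ge0$. Let $D$ and $D'$ be large constants.

\medskip\noindent\emph{The case $s^2\le p/D$.} Put $A=\log(p/s^2)$ and $d=\lfloor p^{1/2}\rfloor$. By \eqref{eqOrder}, the $sd$ largest $a_w$ exceed $cA^{1/2}$. Divide their indices into $s$ groups of size $d$, with selection vector $u$. Let $\pi_1$ be the law of
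\[
b=\sigma u/(u^T\Psi u)^{1/2},\qquad \sigma^2=sA/(16\kappa^2n)\le1,
\]
and let $\pi_0$ be the law of $-b$. Then $a^Tb\ge csA/n^{1/2}$.

Let $\chi^2$ be the divergence of the law of $Y'$ under $\pi_1$ from $Q=\varphi_{1+\sigma^2}$. Use \eqref{eqMehler} and $(1-x)^{-1}\le e^{2|x|}$ for $|x|\le1/2$. This gives $\E_Z\chi^2\le\E e^{|W|}-1$, where $W=Au^T\Psi u'/(8\kappa)$. For each integer $j\ge1$,
\[
\E(u^T\Psi u')^j=\langle\E u^{\otimes j},\Psi^{\otimes j}\E u^{\otimes j}\rangle\le\kappa^j\E(u^Tu')^j .
\]
Also $(e^{|x|}-1)^2\le2(\cosh2x-1)$ and $s/d\le2e^{-A/2}$. Hence, by \eqref{eqBin},
\[
(\E_Z\chi^2)^2\le2(\E e^{Au^Tu'/4}-1)\le2\{\exp(2e^{-A/4})-1\}.
\]
This is arbitrarily small when $D$ is large. By Markov's inequality, with probability at least $1-\delta/2$ the law of $Y'$ is within $\delta/2$ of $Q$. As $Q$ is symmetric, the same then holds under $\pi_0$. So \eqref{eqTest} gives $\ell_n\ge csA/n\ge cs\psi/n$.

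\medskip\noindent\emph{The case $s^2>p/D$.} Here $\psi\le\log(eD)$. The parametric bound therefore suffices unless $s\ge D'n^{1/2}$, which we now assume.

\begin{lemma}\label{lemMoment}
For an integer $K\ge1$ and $\mu\in\mathbb R$, there are probability measures $\nu_0,\nu_1$ on $[-K^{1/2}/4,K^{1/2}/4]$, with equal means, such that $\nu_0(\mathbb R\setminus\{0\})$ and $\nu_1(\mathbb R\setminus\{\mu\})$ are at most $8|\mu|K^{1/2}$, and
\[
\chi^2(\nu_1*\varphi_1,\nu_0*\varphi_1)\le C\mu^2K2^{-K}.
\]
\end{lemma}

\begin{proof}
If $8|\mu|K^{1/2}\ge1$, take both measures to be the point mass $\delta_0$. Otherwise put $\varrho=K^{1/2}/4$, so that $|\mu|\le\varrho/2$. For a polynomial $P$ of degree at most $K$, Bernstein's inequality states that $|P'(x)|\le K(\varrho^2-x^2)^{-1/2}\sup_{[-\varrho,\varrho]}|P|$. Hence $|P(\mu)-P(0)|\le8|\mu|K^{1/2}\sup|P|$. By the Hahn--Banach and Riesz theorems there is a signed measure $\zeta$ on $[-\varrho,\varrho]$, of total variation norm at most $8|\mu|K^{1/2}$, with $\int P\,d\zeta=P(\mu)-P(0)$ for all such $P$. Its positive and negative parts have a common mass $z\le1/2$. Set
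\[
\nu_0=(\delta_0+\zeta_+)/(1+z),\qquad \nu_1=(\delta_\mu+\zeta_-)/(1+z).
\]
Their moments agree up to order $K$, and those of order $k>K$ differ by at most $12|\mu|K^{1/2}\varrho^k$. Since $\nu_0*\varphi_1\ge\varphi_1/2$, the Hermite expansion bounds the divergence by $C\mu^2K\sum_{k>K}\varrho^{2k}/k!$. Each term of the sum is at most $(e/16)^k$.
\end{proof}

Let $\mathcal J$ index the $m=\min(2n,p-1)$ largest $a_w$. With probability tending to one, $\|Z_{\mathcal J}\|\le Cn^{1/2}$, and $\|a_{\mathcal J}\|^2\ge cnL$ by \eqref{eqOrder} applied to $\lfloor n/4\rfloor$.

Write $Z_{\mathcal J}=G\Psi_{\mathcal{JJ}}^{1/2}$, with $G$ standard Gaussian. The row space of $G$ is uniformly distributed, with codimension $m-N\ge\gamma m/2$. With probability tending to one, the distance of $\Psi_{\mathcal{JJ}}^{-1/2}a_{\mathcal J}$ from it is therefore at least $c\|a_{\mathcal J}\|$. The same holds, with another constant, for the distance of $a_{\mathcal J}$ from the row space of $Z_{\mathcal J}$. So there is a unit vector $x$, supported on $\mathcal J$, with $Zx=0$ and $a^Tx\ge c\|a_{\mathcal J}\|$.

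Set $K=\lceil\log_2(2+s^2/n)\rceil$ and $\mu=c_2s(mK)^{-1/2}x$, with $c_2$ small. For $w\in\mathcal J$, draw $\theta_w$ and $\theta'_w$ independently from the measures $\nu_0$ and $\nu_1$ associated with $\mu_w$. Let $\pi_1$ be the law of $\theta/\|Z_{\mathcal J}\|$, and $\pi_0$ that of $(\theta'-\mu)/\|Z_{\mathcal J}\|$.

Under either prior the expected number of non-zero entries is at most $8K^{1/2}\|\mu\|_1\le8c_2s$. For small $c_2$, sparsity thus holds with probability at least $1-\delta/2$.

Let $\Gamma=Z_{\mathcal J}/\|Z_{\mathcal J}\|$. Since $Z\mu=0$, the two laws of $Y'$ are those of $\Gamma\theta+\varepsilon'$ and $\Gamma\theta'+\varepsilon'$. They arise from $\theta+\xi$ and $\theta'+\xi$, with $\xi$ a standard normal vector, on multiplying by $\Gamma$ and adding independent $N(0,I-\Gamma\Gamma^T)$ noise. Their chi-squared divergence is therefore at most
\[
\exp(CK2^{-K}\|\mu\|^2)-1\le\exp(Cc_2^2)-1,
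\]
which is as small as we please.

Finally, the means of $a^T\theta$ and $a^T(\theta'-\mu)$ differ by $a^T\mu\ge cc_2\|a_{\mathcal J}\|s/(nK)^{1/2}$. Their standard deviations are at most $\|a_{\mathcal J}\|K^{1/2}/4$. The ratio of the first quantity to the second is at least $cc_2s/(Kn^{1/2})$, which is large when $D'$ is. By Chebyshev's inequality, \eqref{eqTest} applies with $t=a^T\mu/(2\|Z_{\mathcal J}\|)$, and gives
\[
\ell_n\ge c(s/n)(L/K)^{1/2}.
\]
If $s^2>p$, then $K\le CB$. If $p/D<s^2\le p$, then $K\le CL$ and $\psi\le\log(eD)$. In both cases $\ell_n\ge cs\psi/n$. \qed

\subsection{Proof of Proposition \ref{propRootn}}

Suppose that $sL=O(n^{1/2})$. Then \eqref{eqRange} holds for large $n$, because $p<s^{2+\gamma}$ implies $(p/s)^\gamma\le s^{3/4}$. If $s^2>p$ then $\psi<1$. Otherwise
\begin{equation}\label{eqSplit}
s\psi=sL+s\log(n/s^2).
\end{equation}
So $s\psi=O(n^{1/2})$, and Proposition \ref{propUpper} gives $\ell_n=O_p(n^{-1/2})$.

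If $sL=o(n^{1/2})$, then \eqref{eqSplit} gives $s\psi=o(n^{1/2})$, and regime (III) does not occur. Also $V_n/\tau\to1$, $\|q\|^2\ge c/n$, and $q^T\varepsilon$ is exactly $N(0,\tau\|q\|^2)$. This proves the normal limit. The variance bound follows from \eqref{eqEff} and the minimality of $\|q\|$.

Conversely, $\ell_n=O_p(n^{-1/2})$ implies $s\psi=O(n^{1/2})$ by Proposition \ref{propLower}. If $s^2\le p$, then $\psi\ge1$, so $s=O(n^{1/2})$ and \eqref{eqSplit} gives $sL=O(n^{1/2})$. If $s^2>p$, then $s/B^{1/2}=O(n^{1/2})$. This forces $s=O(n^{1/2})$, hence $p=O(n)$ and $L=O(1)$. \qed

\subsection{Proof of Proposition \ref{propRange}}

We use the reduction of \S\ref{secLowerProof}, with $\Psi=I$ and $a\ge0$. Here $r_n$ is of order $s/n$. Fix a small $\delta$ and put $k=\lfloor s/D_0\rfloor$, where $D_0$ will depend only on $\delta$. Let $D\ge4$ be an arbitrary constant, and set
\[
d=\lfloor k/D\rfloor,\qquad m=kd,\qquad \sigma^2=k/N,\qquad Q=\varphi_{1+\sigma^2}.
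\]
Then $k/d\to D$, $\sigma\to0$ and $\sigma=n^{-o(1)}$.

Let $\mathcal J$ index the $m$ largest $a_w$. By \eqref{eqOrder} these exceed $c(\log D)^{1/2}$. Let $u_1$ be a selection vector for a division of $\mathcal J$ into $k$ groups of size $d$. Let $u_2$ be a selection vector for $k$ groups of size $d'=\lfloor p/(2k)\rfloor$ outside $\mathcal J$. We take $\pi_1$ to be the law of $N^{-1/2}u_1$, and $\pi_0$ to be a reweighting of the law of $-N^{-1/2}u_2$.

It suffices to find weights for which the two laws of $Y'$ are within $\delta$, with probability at least $1-\delta-o(1)$. For then \eqref{eqTest} gives $\ell_n\ge c(k/n)(\log D)^{1/2}$, with $c$ and $D_0$ independent of $D$, and $D$ is arbitrary.

\medskip\noindent\emph{Imitation by a reweighted Gaussian vector.} Let $Q\mathcal L_1$ be the density of $Y'$ under $\pi_1$. Write $\bar\E$ for expectation over $Z$ and an independent $y\sim Q$. For $0\le j\le k$ we have $[1-j/\{N(1+\sigma^2)\}]^{-N}\le e^j$. So \eqref{eqMehler} and \eqref{eqBin} give
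\[
\limsup\bar\E\mathcal L_1^2\le e^{D(e-1)}.
\]

Fix an integer $K$, and let $e_K=\sum_{j=1}^K1/j!$. Choose bounded functions $\phi_1,\dots,\phi_K$ with $\E\phi_i(\xi)H_j(\xi)=1\{i=j\}$ for $0\le j\le K$. They exist because no non-zero polynomial is orthogonal to all bounded functions. Put
\[
F=d^{-1}\sum_{i=1}^K\sigma^{-i}\phi_i,\qquad \omega(z)=\prod_{w\in\mathcal J}\{1+F(Z_w^Tz/\|z\|)\},
\]
where $Z_w$ is a column of $Z$. Then $\E F(\xi)=0$ and $\|F\|_\infty\le n^{-1+o(1)}$, so $\omega\ge0$ for large $n$. For standard normal $\xi,\xi'$ with correlation $U$, and for $|\mu|\le1$, the Hermite expansion gives
\begin{align}
d^2\,\E F(\xi)F(\xi')&=\sum_{j=1}^K(U/\sigma^2)^j/j!+O(\sigma^{-2K}|U|^{K+1}),\label{eqF1}\\
d\,\E F(\mu+\xi)&=\sum_{j=1}^K(\mu/\sigma)^j/j!+O(\sigma^{-K}|\mu|^{K+1}).\label{eqF2}
\end{align}
Let $\mathcal L_0(y)$ be the posterior mean of $\omega(z)$ in the auxiliary model $z\sim\varphi_{\sigma^2}$, $y\mid z\sim N(z,I)$.

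To compute $\bar\E\mathcal L_0^2$, draw $z$ and $z'$ independently from this posterior, and let $U$ be the cosine of the angle between them. Averaging over $Z$ gives $\bar\E\mathcal L_0^2=\E[1+\E\{F(\xi)F(\xi')\mid U\}]^m$. The coordinate pairs of $(z,z')$ are independent and normal, with correlation $\sigma^2/(1+\sigma^2)$. So $U$ is within $n^{-1/4}$ of this value, except with probability $C\exp(-cn^{1/2})$. The integrand is always at most $\exp(m\|F\|_\infty^2)\le\exp(n^{o(1)})$. By \eqref{eqF1},
\[
\bar\E\mathcal L_0^2\to e^{De_K}.
\]

Next, $\bar\E\mathcal L_0\mathcal L_1$ is the mean of $\omega(z)$ when $y=N^{-1/2}Zu_1+\varepsilon'$ and $z$ is drawn from the auxiliary posterior given $y$. Condition on $(y,z,u_1)$. The unselected columns are standard normal, independent of each other and of the selected ones, so their factors have mean one. For each of the $k$ selected columns, $Z_w^Tz/\|z\|$ is normal with variance $1-O(n^{-1})$ and mean
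\[
\mu=\frac{y^Tz}{N^{1/2}(1+\sigma^2)\|z\|}=\sigma\{1+o_p(1)\}.
\]
By Jensen's inequality and $\log(1+F)\ge F-F^2$, the conditional mean of $\omega(z)$ is at least
\[
\exp\{k\,\E F(\mu+\xi)-O(k\|F\|_\infty^2+k\|F\|_\infty/n)\}.
\]
By \eqref{eqF2} this tends in probability to $e^{De_K}$. Fatou's lemma now gives
\begin{equation}\label{eqL2}
\limsup\bar\E(\mathcal L_1-\mathcal L_0)^2\le e^{D(e-1)}-e^{De_K},
\end{equation}
which is arbitrarily small for large $K$.

\medskip\noindent\emph{Replacing the Gaussian vector by a sparse one.} Let $b=-N^{-1/2}u_2$, and define
\[
G_y(z)=\omega(z)\varphi_1(y-z),\qquad \widetilde Q(y)=\E_{u_2}G_y(Zb),\qquad \bar Q=Q\mathcal L_0 .
\]
Norms of $G_y$ are taken with respect to $\varphi_{\sigma^2}$, which is the density of $Zb$ given $Z_{\mathcal J}$. Thus $\E\{\widetilde Q(y)\mid Z_{\mathcal J}\}=\|G_y\|_1=\bar Q(y)$. Also $\E\int\bar Q=1$ and, by \eqref{eqMehler} with $b=b'$,
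\[
\E\int\|G_y\|_2^2/Q(y)\,dy\le\exp(m\|F\|_\infty^2)(1+\sigma^2)^N\le e^{2k}.
\]

If $u_2^Tu_2'=j$, the Gaussian vectors $Zb$ and $Zb'$ have coordinatewise correlation $j/k$, and are independent when $j=0$. For vectors with correlation $\varrho\in[0,1]$, the hypercontractive inequality of Nelson (1973) states that $\E G(z)G(z')\le\|G\|_{1+\varrho}^2$. Interpolation gives $\|G\|_{1+j/k}\le\|G\|_1^{1-t}\|G\|_2^t$, where $t=2j/(k+j)$. Since $\bar Q+Q\ge\bar Q^{1-t}Q^t$, H\"older's inequality yields
\[
\E\int\frac{G_y(Zb)G_y(Zb')}{\bar Q+Q}\,dy\le\Bigl(\E\int\bar Q\Bigr)^{1-t}\Bigl(\E\int\frac{\|G_y\|_2^2}{Q}\Bigr)^t\le e^{4j}.
\]
Pairs with $j=0$ do not contribute to the conditional variance of $\widetilde Q$. As $j$ is binomial with index $k$ and parameter $1/d'$, and $k/d'\le3/D_0^2$,
\[
\E\int\frac{(\widetilde Q-\bar Q)^2}{\bar Q+Q}\le\E(e^{4j}1\{j\ge1\})\le\exp(3e^4/D_0^2)-1 .
\]
Choose $D_0$ in terms of $\delta$, and then $K$ in terms of $\delta$ and $D$. The Cauchy--Schwarz inequality and \eqref{eqL2} give $\E\int|\widetilde Q-Q\mathcal L_1|\le\delta^2$ for large $n$.

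Let $\pi_0$ give each $b$ a weight proportional to $\omega(Zb)$. The corresponding density of $Y'$ is $\widetilde Q/\int\widetilde Q$, whose total variation distance from $Q\mathcal L_1$ is at most $\int|\widetilde Q-Q\mathcal L_1|$. By Markov's inequality this is at most $\delta$ with probability at least $1-\delta$. \qed

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Armstrong, T. B., Koles\'ar, M. and Kwon, S. (2020). Bias-aware inference in regularized regression models. arXiv:2012.14823.

Battey, H. S. and Reid, N. (2021). On inference in high-dimensional regression. arXiv:2106.12001. Numbering refers to the arXiv version.

Bellec, P. C. and Zhang, C.-H. (2022). De-biasing the lasso with degrees-of-freedom adjustment. \emph{Bernoulli}, 28, 713--743.

Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. \emph{Ann. Statist.}, 45, 615--646.

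Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.}, 39, 1012--1041.

Carpentier, A., Delattre, S., Roquain, E. and Verzelen, N. (2021). Estimating minimum effect with outlier selection. \emph{Ann. Statist.}, 49, 272--294.

Collier, O., Comminges, L. and Tsybakov, A. B. (2017). Minimax estimation of linear and quadratic functionals on sparsity classes. \emph{Ann. Statist.}, 45, 923--958.

Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, vol.~I, 317--366. North-Holland.

Han, T. S. and Verd\'u, S. (1993). Approximation theory of output statistics. \emph{IEEE Trans. Inform. Theory}, 39, 752--772.

Ingster, Y. I., Tsybakov, A. B. and Verzelen, N. (2010). Detection boundary in sparse regression. \emph{Electron. J. Stat.}, 4, 1476--1526.

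Javanmard, A. and Montanari, A. (2014). Confidence intervals and hypothesis testing for high-dimensional regression. \emph{J. Mach. Learn. Res.}, 15, 2869--2909.

Javanmard, A. and Montanari, A. (2018). Debiasing the lasso: optimal sample size for Gaussian designs. \emph{Ann. Statist.}, 46, 2593--2622.

Jin, J. and Cai, T. T. (2007). Estimating the null and the proportion of nonnull effects in large-scale multiple comparisons. \emph{J. Amer. Statist. Assoc.}, 102, 495--506.

Kotekal, S. and Gao, C. (2024). Optimal estimation of the null distribution in large-scale inference. arXiv:2401.06350.

Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields}, 113, 221--253.

Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.

Nelson, E. (1973). The free Markoff field. \emph{J. Funct. Anal.}, 12, 211--227.

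Spencer, J. (1985). Six standard deviations suffice. \emph{Trans. Amer. Math. Soc.}, 289, 679--706.

van de Geer, S., B\"uhlmann, P., Ritov, Y. and Dezeure, R. (2014). On asymptotically optimal confidence regions and tests for high-dimensional models. \emph{Ann. Statist.}, 42, 1166--1202.

Xie, J. and Huang, D. (2026). Linear functional testing with general loadings in sparse regression: separation rates and computational barriers. arXiv:2605.21360.

Zhang, C.-H. and Zhang, S. S. (2014). Confidence intervals for low dimensional parameters in high dimensional linear models. \emph{J. R. Statist. Soc. B}, 76, 217--242.

}
\end{document}
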